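\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.15in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremnn}{Theorem}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{corollaryalpha}[theoremalpha]{Corollary}

\theoremstyle{definition}
\newtheorem*{examplenn}{Example}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\AAA}{\mathbf{A}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ol}{\overline}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\noi}{\noindent}

\begin{document}

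\title{A Sharp Incidence Theorem for Points and Planes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Let $Z$ be a set of $n$ points and $\HH$ a set of $m$ planes in $\PP^3$, over a field $K$ of characteristic $p\ge 0$. A basic question of incidence geometry is how large the number
\[ I(Z,\HH)\ =\ \#\{(z,\Pi)\in Z\times \HH \mid z\in \Pi\} \]
can be. Some hypothesis is needed, since all the points might lie on a line common to all the planes. Over the real numbers, estimates of the correct order under non-degeneracy conditions were found by Elekes and Toth \cite{ET}. Over arbitrary fields the fundamental result is due to Rudnev:

\begin{theoremnn}[\cite{Rudnev}]
Assume that $m\ge n$ and that at most $k$ points of $Z$ are collinear. If $p>0$, assume also that $n=O(p^2)$. Then
\[ I(Z,\HH)\ =\ O\big(m\sqrt n+km\big). \]
\end{theoremnn}

\noi This has become a standard tool in the study of sums and products (see for instance \cite{RRS}). Rudnev's proof, like the shorter one of de Zeeuw \cite{dZ}, reduces the problem to counting intersections of lines in space. These are controlled by the theory of ruled surfaces, following Guth--Katz \cite{GK} and Koll\'ar \cite{Kollar}. The constants that emerge are large: already in Koll\'ar's bound for lines the coefficient exceeds $29$.

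The problem we consider here is to find the true maximum. As far as we know, this has been open, even asymptotically, throughout the critical range in which $m=n$ and $k$ is comparable to $\sqrt n$. There is a natural candidate.

\begin{examplenn}
Fix $2\le a\le k$. On a smooth quadric take $a$ lines from one ruling and $k$ from the other, let $Z$ be the resulting grid of $n=ak$ points, and let $\HH$ consist of the tangent planes at these points. No line contains more than $k$ of the points, or lies in more than $k$ of the planes. Each plane cuts the quadric in two lines of the grid, and so contains $k+a-1$ points of $Z$. Thus $I(Z,\HH)=n\big(k+\frac nk-1\big)$. \qed
\end{examplenn}

Our first result shows that grids cannot be beaten once $k\ge\lfloor\sqrt{2n}\rfloor$, or equivalently once $n\le k(k+2)/2$.

\begin{theoremalpha}\label{ThmA}
Let $k$ be a positive integer such that no line contains more than $k$ points of $Z$ or lies in more than $k$ planes of $\HH$. Assume that
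\[ m,n\ \le\ \frac{k(k+2)}{2}, \]
and if $p>0$ that $m,n\le pk$. Then
\[ I(Z,\HH)\ \le\ \frac m2\Big(k+\frac mk-1\Big)+\frac n2\Big(k+\frac nk-1\Big). \]
If equality holds and $m+n>0$, then $m=n$ is divisible by $k$, and the generic projection of $Z$ to $\PP^2$ is the complete intersection of curves of degrees $n/k$ and $k$.
\end{theoremalpha}

\noi So over $\RR$ or $\CC$, for $n$ points and $n$ planes in this range, the maximum is exactly $n(k+\frac nk-1)$ whenever $k$ divides $n$. For $k=\lfloor c\sqrt n\rfloor$ with $c\ge\sqrt2$ fixed, it is
\[ \Big(c+\frac1c+o(1)\Big)\,n^{3/2}. \]
The root systems $F_4$ and $H_4$ also achieve equality, and they show that the inequality can fail for $k=\lfloor\sqrt{2n}\rfloor-1$. In positive characteristic one cannot replace $pk$ by $(p+2)k$. (See Examples \ref{Roots} and \ref{FiniteField}.)

Theorem \ref{ThmA} leads to a sharp statement involving no hypothesis on planes.

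\begin{theoremalpha}\label{ThmB}
Suppose that at most $k$ points of $Z$ are collinear, and that $k<n\le \frac{k(k+2)}2-1$. If $p>0$, assume that $n<pk$. Then at most $n$ planes contain $k+\frac nk-1$ or more points of $Z$.
\end{theoremalpha}

\noi Here again grids attain the bound. We also recover Rudnev's theorem with small constants, and with no restriction on $n$.

\begin{corollaryalpha}\label{CorC}
Let $n\ge1$, and let $\kappa\ge\sqrt{2n}$ be a real number such that at most $\kappa$ points of $Z$ are collinear. If $p>0$, assume that $\kappa\ge n/p$. Then for every set $\HH$ of $m$ planes,
\[ I(Z,\HH)\ \le\ \Big(m+\frac n2\Big)\Big(\kappa+\frac n\kappa\Big). \]
If moreover $m\ge n$ and no line lies in more than $\kappa$ of the planes, then
\[ I(Z,\HH)\ \le\ m\Big(\kappa+\frac n\kappa\Big). \]
\end{corollaryalpha}

\noi We do not determine the maximum below the threshold $\sqrt{2n}$. For $1\le c<\sqrt2$ our results only place the optimal coefficient of $n^{3/2}$ between $c+\frac1c\ge2$ and $3/\sqrt2=2.12\ldots$\,. Nor do we claim that the bounds for $I(Z,\HH)$ are optimal when $m\ne n$.

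Let us indicate why projections to the plane should be relevant. As in \cite{Rudnev}, the Klein correspondence turns $Z$ and $\HH$ into a configuration of lines, and as in \cite{Kollar} we count their intersections through the arithmetic genus of their union. The new point is that this curve can be made to have a hyperplane section consisting of two plane sets: the generic projection of $Z$, and that of $\HH$ viewed in the dual space. Castelnuovo's method then bounds $I(Z,\HH)$ in terms of their Hilbert functions. Complete intersections give the largest contribution, unless the curves of low degree through one of the projections have a fixed component carrying too many points. In that case we differentiate with respect to the center of projection, and find that the component comes from a curve in $\PP^3$. Flecnodes and polynomial partitioning are not needed.

The estimate for Hilbert functions occupies \S1, and the lifting statement is proved in \S2. In \S3 we deduce the results stated above and give some examples. Enlarging $K$ affects neither hypotheses nor conclusions, so we assume from now on that it is algebraically closed. A point, plane or flag is \emph{generic} if it is a generic point over $K$ of the corresponding parameter space, with coordinates in an algebraically closed extension. We write $\ol Z\subseteq\PP^2$ for the projection of $Z$ from a generic point.

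\section{Hilbert Functions of Points in the Plane}

In this section we recall the structure of the Hilbert function of a finite plane set, and use it to bound the invariant that will control incidences.

For a finite set $W$ in projective space, denote by $h_W(t)$ the number of conditions that $W$ imposes on forms of degree $t$, with $h_W(t)=0$ for $t<0$. Put $\Delta h_W(t)=h_W(t)-h_W(t-1)$ and
\[ \gamma(W)\ =\ \sum_{t\ge0}\big(\#W-h_W(t)\big)\ =\ \sum_{t\ge 0}t\cdot\Delta h_W(t). \]
Now suppose that $W\subseteq\PP^2$ is non-empty, and let $\sigma$ be the least degree of a curve containing it. Then $\Delta h_W$ is the Hilbert function of an Artinian quotient of a polynomial ring in two variables. Hence $\Delta h_W(t)=t+1$ for $0\le t<\sigma$, and $\Delta h_W$ is non-increasing for $t\ge\sigma-1$. The following well-known fact is due to Davis \cite{Davis}; see also \cite{EP}.

\begin{lemma}\label{Davis}
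Suppose that $\Delta h_W(t)=\Delta h_W(t+1)=e$, where $0<e\le t$. Then some curve of degree $e$ contains all but at most
\[ \sum_j\max\{\Delta h_W(j)-e,\,0\} \]
of the points of $W$.
\end{lemma}

\noi Since we need this in all characteristics, we include a proof in Appendix \ref{App}.

Say that $W$ is \emph{$k$-sparse} if for every $e\ge1$, each curve of degree $e$ contains at most $ek$ points of $W$. It is enough to check this for reduced irreducible curves.

\begin{proposition}\label{Sparse}
Let $k$ be a positive integer, and let $W\subseteq\PP^2$ be a $k$-sparse set of $n$ points, where $1\le n\le k(k+2)/2$. Then
\[ \gamma(W)\ \le\ \frac n2\Big(k+\frac nk-2\Big). \]
If equality holds, then $k$ divides $n$, and $W$ is the complete intersection of curves of degrees $n/k$ and $k$.
\end{proposition}

\noi When Lemma \ref{Davis} never applies, this is essentially the calculation of Gruson and Peskine \cite{GP1} for a connected numerical character. The issue is to combine several connected pieces.

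\begin{proof}
For $0\le i<\sigma$, the integers $t$ with $\Delta h_W(t)>i$ form an interval $[\,i,\ i+\lambda_i-1\,]$. These intervals are nested, so
\[ \lambda_0>\lambda_1>\dots>\lambda_{\sigma-1}\ge1,\qquad \sum\lambda_i=n. \]
In particular $\sigma(\sigma+1)\le 2n\le k(k+2)$, whence $\sigma\le k$. Summing $t$ over each interval gives
\begin{equation}\label{GammaLambda}
2\gamma(W)+2n\ =\ \sum_i\lambda_i(\lambda_i+2i+1).
\end{equation}

Cut the sequence $(\lambda_i)$ into blocks, starting a new block at each index $e$ for which $\lambda_{e-1}\ge\lambda_e+3$. At such an index, $\Delta h_W$ takes the value $e$ at both $e+\lambda_e$ and $e+\lambda_e+1$. By Lemma \ref{Davis}, some curve of degree $e$ then contains at least $\lambda_0+\dots+\lambda_{e-1}$ points of $W$. The same is trivially true for $e=\sigma$. Since $W$ is $k$-sparse, the mean of the $\lambda_i$ over the first block is at most $k$. The means of successive blocks are strictly decreasing.

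Consider a block $e\le i<e'$, with mean $\mu$. On it $\lambda_i$ is strictly decreasing, while $\lambda_i+2i+1$ is non-decreasing. So by Chebyshev's sum inequality,
\begin{equation}\label{Cheb}
\sum_{e\le i<e'}\lambda_i(\lambda_i+2i+1)\ \le\ (e'-e)\,\mu\,(\mu+e+e')\ =\ \iint_{[e,e']\times[0,\mu]}2(u+v)\,du\,dv,
\end{equation}
with equality only if $\lambda_i+2i$ is constant on the block.

The union $D$ of the rectangles $[e,e']\times[0,\mu]$ is a staircase of area $n$ inside the square $[0,k]^2$. Let $r(u)$ and $c(v)$ be the lengths of its vertical and horizontal slices. These slices are intervals starting at $0$, so \eqref{GammaLambda} and \eqref{Cheb} yield
\[ 2\gamma(W)+2n\ \le\ \int_0^k r(u)^2\,du+\int_0^k c(v)^2\,dv. \]
We finish with the familiar Cauchy--Khinchin inequality for row and column sums. Namely, expanding the square shows that
\begin{equation}\label{Square}
0\ \le\ \iint_{[0,k]^2}\Big(\mathbf 1_D-\frac{r(u)}k-\frac{c(v)}k+\frac n{k^2}\Big)^2\ =\ n+\frac{n^2}{k^2}-\frac1k\Big(\int r^2+\int c^2\Big).
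\end{equation}
Thus $2\gamma(W)+2n\le nk+n^2/k$, as required.

Suppose that equality holds. By \eqref{Square}, $\mathbf 1_D$ is almost everywhere the sum of a function of $u$ and a function of $v$. As it takes at most two values, one of these functions is constant. So there is a single block, and $D=[0,\sigma]\times[0,\mu]$ with $\sigma=k$ or $\mu=k$. Equality in \eqref{Cheb} gives $\lambda_i=\mu+\sigma-1-2i$, and then $\lambda_{\sigma-1}\ge1$ forces $\mu\ge\sigma$. Hence in either case $\mu=k$ and $n=\sigma k$. Moreover $\Delta h_W(k)<\sigma$.

Let $F$ be a non-zero form of degree $\sigma$ vanishing on $W$. Because $\Delta h_W(k)<\sigma$, there is a form $G$ of degree $k$ that vanishes on $W$ and is not divisible by $F$. Their greatest common divisor has degree $e<\sigma$. By B\'ezout's theorem it vanishes at no fewer than
\[ \sigma k-(\sigma-e)(k-e)\ =\ e(k+\sigma-e) \]
points of $W$. Sparseness forces $e=0$, and so $W=\{F=G=0\}$.
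\end{proof}

\section{Lifting Curves from a Generic Projection}

The generic projection of a finite set in $\PP^3$ can lie on a plane curve that does not come from any space curve of the same degree: compare the unexpected cones of Chiantini and Migliore \cite{CM}. We show here that this cannot happen when there are enough points.

\begin{proposition}\label{Lifting}
Let $Z\subseteq\PP^3$ be a finite set whose generic projection $\ol Z$ lies on a reduced irreducible curve $C$ of degree $e\ge2$. Assume that $p=0$ or $p>e$, and that
\[ \#Z\ >\ \max\{\,e(e+1),\ 2e(e-1)\,\}. \]
Then $Z$ lies on an irreducible curve of degree $e$, defined over some extension of $K$.
\end{proposition}

\noi This is an analogue for projections of Laudal's lemma \cite{Laudal} on plane sections, and differentiating the equation of $C$ is in the spirit of Gruson and Peskine \cite{GP2}. The geometry behind the second step below is that of Cayley's description of coisotropic line complexes \cite[Chapter 4]{GKZ}. We argue directly, in order to keep track of the characteristic.

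\begin{proof}
Choose affine coordinates with $Z\subseteq\AAA^3$. Let the center of projection be $P=(P_1,P_2,P_3)$, where the $P_i$ are indeterminates, and put $L=K(P)$. Then $z$ projects to $[z-P]$. Since $\#Z>e^2$, the curve $C$ is the only one of its degree through $\ol Z$. It is therefore defined by an absolutely irreducible form
\[ F=F(P,w)\ \in\ L[w_1,w_2,w_3] \]
of degree $e$ in $w$. Write $F_P$ and $F_w$ for its gradients in the two sets of variables. Differentiating the identity $F(P,z-P)=0$ gives
\begin{equation}\label{Gradients}
F_P=F_w\quad\text{at } w=z-P,\ \text{ for every } z\in Z.
\end{equation}

\smallskip
\noi\emph{Step 1: Construction of a lift.} By \eqref{Gradients} and Euler's formula, the form $w\cdot F_P$ of degree $e+1$ vanishes on $\ol Z$. As $\#Z>e(e+1)$, B\'ezout's theorem gives $w\cdot F_P=(w\cdot b)F$ for some $b\in L^3$. By exactness of the Koszul complex of $w_1,w_2,w_3$, we can write
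\[ F_P-bF\ =\ w\times Q \]
for a vector $Q$ of forms of degree $e-1$. At $w=z-P$ we then have $F_w=w\times Q$. So the form $F_w\cdot Q$, of degree $2e-2$, vanishes on $\ol Z$. As $\#Z>2e(e-1)$, it is divisible by $F$. Consequently
\[ F_w\times F_P\ \equiv\ (F_w\cdot Q)\,w-(F_w\cdot w)\,Q\ \equiv\ 0\pmod F. \]
Let $M$ be the fraction field of $L[w]/(F)$. The vector $F_w$ is non-zero in $M^3$, and therefore
\begin{equation}\label{Tau}
F_P\ =\ \tau F_w
\end{equation}
for some $\tau\in M$, homogeneous of degree one in $w$.

If $z\in Z$ projects to a smooth point of $C$, then $\tau$ is regular at $w=z-P$, and by \eqref{Gradients} its value there is $1$. The number of such points $z$ is greater than
\begin{equation}\label{Smooth}
2e(e-1)-\binom{e-1}2\ \ge\ e^2 .
\end{equation}
In particular $\tau\ne0$, and
\[ x\ =\ P+\frac w\tau \]
defines a rational map $C\dashrightarrow\AAA^3$. The closure $\widetilde C\subseteq\PP^3$ of its image is an irreducible curve over $\ol L$. It projects birationally from $P$ onto $C$, and it contains the points $z$ just counted.

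\smallskip
\noi\emph{Step 2: The lift has degree $e$.} It suffices to show that $P\notin\widetilde C$.

A $K$-derivation $\theta$ of $M$ is determined by the pair $(\theta P,\theta w)\in M^3\times M^3$, which is subject only to the condition $F_P\cdot\theta P+F_w\cdot\theta w=0$. Thus by \eqref{Tau}, each $v\in M^3$ gives a derivation $\delta_v=(v,-\tau v)$. Let $\Hess$ be the symmetric bilinear form given by the second derivatives of $F$ in all six variables. Applying an arbitrary derivation $\theta$ to \eqref{Tau} and pairing with $v$, one finds
\begin{equation}\label{Hessian}
\Hess(\theta,\delta_v)\ =\ \theta(\tau)\,(F_w\cdot v).
\end{equation}
Set $N=\{u\in M^3\mid F_w\cdot u=0\}$. We claim that
\begin{equation}\label{Invariance}
\delta_u(x)=0\quad\text{and}\quad\delta_u(N)\subseteq N\qquad\text{for all }u\in N.
\end{equation}
In fact, \eqref{Hessian} shows that $\Hess(\theta,\delta_u)=0$ for every derivation $\theta$. First take $\theta=\delta_v$ with $v\notin N$. By symmetry and \eqref{Hessian} we get $\delta_u(\tau)=0$, and so $\delta_u(x)=u-u=0$. Next take $\theta=(0,v)$ with $v\in N$. This gives $\delta_u(F_w)\cdot v=0$. Since $F_w\cdot v=0$, it follows that $F_w\cdot\delta_u(v)=0$, proving \eqref{Invariance}.

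Now introduce new variables $y=(y_1,y_2,y_3)$, and let $T_j(y)$ be the symmetric $j$-linear form given by the $j$-th partial derivatives of $F(P,y-P)$ with respect to $P$. Its coefficients lie in $L[y]$. We assert that
\begin{equation}\label{Vanishing}
T_j(x)\ \text{ vanishes on } N \text{ for every } j\ge0.
\end{equation}
For $j=0$ this is the equation $F(P,w/\tau)=0$. Granting it for $j$, choose $u,u_1,\dots,u_j\in N$ and apply $\delta_u$ to the relation $T_j(x)(u_1,\dots,u_j)=0$. Since $\delta_uP=u$ and $\delta_ux=0$, the result is
\[ T_{j+1}(x)(u,u_1,\dots,u_j)+\sum_iT_j(x)(u_1,\dots,\delta_uu_i,\dots,u_j)\ =\ 0. \]
The sum vanishes by \eqref{Invariance} and induction, and \eqref{Vanishing} follows.

Suppose that $P\in\widetilde C$, and choose a point on the normalization of $C$ at which $x$ takes the value $P$. The plane $N$ represents the tangent line to $C$, and at this point it specializes to a two-dimensional subspace $N_0\subseteq\ol L{}^3$. By \eqref{Vanishing}, $T_e(P)$ vanishes on $N_0$. But $F$ is homogeneous of degree $e$ in $w$, so
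\[ T_e(P)(u,\dots,u)\ =\ (-1)^e\,e!\,F(P,u). \]
As $e!\ne0$ in $K$, the curve $C$ contains a line. This is a contradiction.

\smallskip
\noi\emph{Step 3: The lift contains $Z$.} Let $P'$ be a point that is generic over $\ol L$, and let $C'=\{F(P',w)=0\}$. This is an irreducible curve of degree $e$ containing the projection of $Z$ from $P'$. By \eqref{Smooth}, the cone over $C'$ with vertex $P'$ meets $\widetilde C$ in more than $e^2$ points, and hence contains it. So $\widetilde C$ projects from $P'$ onto $C'$. Therefore, for each $z\in Z$, the line joining $P'$ to $z$ meets $\widetilde C$. If $z\notin\widetilde C$, this puts $P'$ on the cone over $\widetilde C$ with vertex $z$. That cone is a surface defined over $\ol L$, contradicting the choice of $P'$.
\end{proof}

\section{Counting Incidences}

We now turn to the statements from the Introduction. Regard $\HH$ as a set of points in the dual projective space, and let $\ol\HH$ be its generic projection. Concretely, $\ol\HH$ is the set of lines cut by the planes of $\HH$ on a generic plane. The link with \S1 is the following inequality, which holds with no hypotheses.

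\begin{proposition}\label{Castelnuovo}
For any set $Z$ of $n$ points and any set $\HH$ of $m$ planes in $\PP^3$,
\[ I(Z,\HH)\ \le\ \gamma(\ol Z)+\gamma(\ol\HH)+\min\{m,n\}. \]
\end{proposition}

\begin{proof}
Let $\GG\subseteq\PP^5$ be the Klein quadric. The lines through a point $x$ form a plane $\alpha(x)\subseteq\GG$, and the lines in a plane $\Pi$ form a plane $\beta(\Pi)\subseteq\GG$. Fix a generic flag $P\in\ell\subseteq\Gamma$ in $\PP^3$. The lines meeting $\ell$ are cut out on $\GG$ by a hyperplane $\PP^4$. For $z\in Z$ and $\Pi\in\HH$, consider the lines
\[ A_z=\alpha(z)\cap\PP^4,\qquad B_\Pi=\beta(\Pi)\cap\PP^4. \]
The $A_z$ are pairwise disjoint, because $\ell$ meets no secant of $Z$. Dually, so are the $B_\Pi$. If $z\notin\Pi$, then $A_z\cap B_\Pi$ is empty. If $z\in\Pi$, it is the single point corresponding to the line that joins $z$ to $\Pi\cap\ell$. Hence the reduced union $Y$ of these $m+n$ lines has Hilbert function
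\begin{equation}\label{HilbY}
h_Y(t)\ =\ (m+n)(t+1)-I(Z,\HH)\qquad\text{for } t\gg0.
\end{equation}

The planes $\alpha(P)$ and $\beta(\Gamma)$ lie in $\PP^4$ and meet along a line. So they span a hyperplane $H\subseteq\PP^4$, and $H\cap\GG=\alpha(P)\cup\beta(\Gamma)$. Now $A_z$ meets $H$ only at the point corresponding to the line $Pz$, which lies in $\alpha(P)$ but not in $\beta(\Gamma)$. Similarly $B_\Pi$ meets $H$ only at the point corresponding to $\Pi\cap\Gamma$, which lies in $\beta(\Gamma)$ but not in $\alpha(P)$. In other words,
\[ W\ =\ Y\cap H\ =\ \ol Z\sqcup\ol\HH,\qquad\text{with}\quad \ol Z\subseteq\alpha(P),\quad \ol\HH\subseteq\beta(\Gamma). \]
The linear form defining $\alpha(P)$ in $H$ vanishes on $\ol Z$ and at no point of $\ol\HH$. Considering its multiples, we see that $h_W(t)\ge h_{\ol Z}(t)+h_{\ol\HH}(t-1)$. On the other hand, the equation of $H$ is a non-zerodivisor in the coordinate ring of $Y$, and the quotient surjects onto the coordinate ring of $W$. Therefore
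\[ h_Y(t)-h_Y(t-1)\ \ge\ h_{\ol Z}(t)+h_{\ol\HH}(t-1). \]
Summing over $t\ge 0$ and comparing with \eqref{HilbY} gives $I(Z,\HH)\le\gamma(\ol Z)+\gamma(\ol\HH)+m$. Exchanging the roles of the two planes replaces the last term by $n$.
\end{proof}

Fix $k$, and write
\[ f(x)=\frac x2\Big(k+\frac xk-1\Big),\qquad d(x)=f(x)-f(x-1)=\frac{k-1}2+\frac{2x-1}{2k}. \]

\begin{proof}[Proof of Theorem \ref{ThmA}]
We use induction on $m+n$, the case $m+n=0$ being trivial. Assume that $m+n>0$ and $I(Z,\HH)\ge f(m)+f(n)$, so that in particular $m,n\ge1$. We must show that equality holds and that the configuration is as described. Deleting one point or one plane and applying the induction hypothesis, we find:
\begin{equation}\label{Degrees}
\begin{gathered}
\text{each point of $Z$ lies on at least $d(n)$ planes of $\HH$,}\\
\text{each plane of $\HH$ contains at least $d(m)$ points of $Z$.}
\end{gathered}
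\end{equation}

We claim that $\ol Z$ is $k$-sparse. If not, there is a subset $Z'\subseteq Z$ of $n'\ge ek+1$ points whose generic projection lies on a reduced irreducible curve of degree $e$. When $e=1$ the points of $Z'$ are themselves collinear, contrary to hypothesis. So $e\ge2$. From $ek<n\le k(k+2)/2$ we get
\[ k\ \ge\ 2e-1\ \ge\ e+1\ \ge\ 3, \]
and if $p>0$ then $ek<n\le pk$ gives $e<p$. Thus Proposition \ref{Lifting} applies, and $Z'$ lies on an irreducible curve of degree $e$. At most one plane contains this curve, and any other plane contains at most $e$ points of $Z'$.

Counting the incidences of $Z'$ by means of \eqref{Degrees} now gives $n'\,d(n)\le e(m-1)+n'$. Since $d(n)>1$ and $n'>ek$, it follows that $k\,(d(n)-1)<m-1$, that is,
\begin{equation}\label{mLarge}
m\ >\ n+\frac{k(k-3)}2+\frac12 .
\end{equation}
In particular $m>n>2k$. So $d(m)>\frac{k-1}2+2$, and some plane of $\HH$ does not contain the curve. That plane has at least $d(m)-e$ points in $Z- Z'$, whence
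\[ n\ \ge\ ek+1+d(m)-e\ \ge\ 2k-1+d(m)\ >\ \frac{5k}2 . \]
Together with \eqref{mLarge} this yields $m>k(k+2)/2$, a contradiction. The claim is proved.

The hypotheses are self-dual, so $\ol\HH$ is $k$-sparse as well. Propositions \ref{Castelnuovo} and \ref{Sparse} then show that
\[ I(Z,\HH)\ \le\ \Big(f(n)-\frac n2\Big)+\Big(f(m)-\frac m2\Big)+\min\{m,n\}\ =\ f(m)+f(n)-\frac{|m-n|}2 . \]
Hence $I(Z,\HH)=f(m)+f(n)$ and $m=n$. Moreover $\ol Z$ achieves equality in Proposition \ref{Sparse}, which gives the last assertion of the Theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmB}]
Set $r=k+\frac nk-1$, and note that $r>k\ge2$. Call a plane \emph{rich} if it contains at least $r$ points of $Z$. Suppose that a line containing $c\le k$ points of $Z$ lies in $l$ rich planes. Away from the line these planes are disjoint, so
\[ l\,(r-c)\ \le\ n-c\ =\ k(r-c)-(k-1)(k-c). \]
Thus $l\le k$. If there were $n+1$ rich planes, Theorem \ref{ThmA} would therefore apply to them and give
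\[ (n+1)\,r\ \le\ f(n)+f(n+1)\ =\ nr+d(n+1). \]
But $r-d(n+1)=\frac{k-1}2-\frac1{2k}>0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorC}]
Take $k=\lfloor\kappa\rfloor+1$ and $r=k+\frac nk-1$. Then $n\le\frac{k(k+2)}2-1$, we have $n<pk$ if $p>0$, and $r\le\kappa+\frac n\kappa$. If $n\le k$ then $n\le r$, and both statements follow from $I(Z,\HH)\le mn$.

Assume that $n>k$. By Theorem \ref{ThmB} and its proof, $\HH$ contains $m'\le n$ rich planes, and at most $k$ of them pass through any line. By Theorem \ref{ThmA} they account for at most $f(m')+f(n)\le(m'+n)\,r/2$ incidences. Each of the remaining planes accounts for fewer than $r$. This gives the first inequality. Under the additional hypotheses, Theorem \ref{ThmA} shows that any $n$ of the planes have at most $nr$ incidences with $Z$, and the second inequality follows by averaging.
\end{proof}

\begin{example}\label{Roots}\textbf{(Root systems).}
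Given a root system in $\RR^4$, let $Z\subseteq\PP^3$ be the set of root lines and $\HH$ the set of reflecting planes. The Euclidean polarity exchanges the two. For $F_4$ one has $m=n=24$, at most $4$ points are collinear, and each plane contains a system of type $B_3$ or $C_3$, with $9$ points. For $H_4$ one has $m=n=60$, at most $5$ points are collinear, and each plane contains a system of type $H_3$, with $15$ points. The incidence numbers are
\[ 216=24\,(6+4-1)\qquad\text{and}\qquad 900=60\,(10+6-1). \]
So equality holds in Theorem \ref{ThmA} with $k=6$ and $k=10$ respectively, and in both cases $n=k(k+2)/2$. The Theorem thus recovers the known fact that these sets project to complete intersections; we refer to \cite{CM} and \cite{geproci} for the theory of such \emph{geproci} sets. For $k=5$ and $k=9$ the right-hand side in Theorem \ref{ThmA} would be $211.2$ and $880$. Hence the threshold on $k$ cannot in general be lowered. \qed
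\end{example}

\begin{example}\label{FiniteField}\textbf{(The role of the characteristic).}
Let $p\ge3$, and take all the points and planes of $\PP^3$ defined over $\FF_p$. Then $m=n=p^3+p^2+p+1$, and each plane contains $p^2+p+1$ points. With $k=p^2$ one has $n\le k(k+2)/2$ and $n\le(p+2)k$, but
\[ k+\frac nk-1\ =\ p^2+p+\frac1p+\frac1{p^2}\ <\ p^2+p+1. \]
So Theorem \ref{ThmA} becomes false if $pk$ is replaced by $(p+2)k$. \qed
\end{example}

\begin{example}\textbf{(Sums and products).}
Let $A,B,C\subseteq K$ be non-empty finite sets, and put $n=|A||B||C|$. As in \cite{RRS}, the solutions of $a+bc=a'+b'c'$ are the incidences between the $n$ points $(a,b,c')$ and the $n$ planes $x+cy-b'z=a'$. Both families are Cartesian products in suitable affine charts. So the second part of Corollary \ref{CorC} applies with
\[ \kappa=\max\big\{\sqrt{2n},\ |A|,\ |B|,\ |C|,\ n/p\big\}, \]
the last term being omitted when $p=0$. By Cauchy--Schwarz,
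\[ |A+BC|\ \ge\ \frac{n}{\kappa+n/\kappa}. \]
For instance, $|A+AA|\ge\frac{\sqrt2}3\,|A|^{3/2}$ provided that $p=0$ or $|A|^3\le2p^2$. This is an explicit form of an estimate from \cite{RRS}. \qed
\end{example}

\begin{remark}\textbf{(Below the threshold).}
The configurations in Example \ref{Roots} have bounded size. We do not know whether, in characteristic zero, the inequality of Theorem \ref{ThmA} holds for all $k\ge\sqrt n$ once $m=n$ is sufficiently large. \qed
\end{remark}

\appendix
\section{Proof of Lemma \ref{Davis}}\label{App}

Let $S$ be the homogeneous coordinate ring of $\PP^2$ and $I\subseteq S$ the ideal of $W$. Choose a linear form $y$ vanishing at no point of $W$, and use bars to denote images in $\ol S=S/(y)$. Then $\Delta h_W$ is the Hilbert function of $\ol S/\ol I$. By hypothesis $U=\ol I_t$ has dimension $t+1-e>0$, and
\[ \dim\,(\ol S_1\cdot U)\ \le\ \dim\ol I_{t+1}\ =\ \dim U+1. \]
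Let $g$ be the greatest common divisor of the binary forms in $U$. The kernel of $U\otimes\mathcal O_{\PP^1}\to\mathcal O_{\PP^1}(t)$ is a sum of $t-e$ line bundles $\mathcal O(-a_i)$, with $a_i\ge1$ and $\sum a_i=t-\deg g$. The displayed inequality says that every $a_i=1$. Hence $\deg g=e$ and $U=g\cdot\ol S_{t-e}$.

Let $J\subseteq I$ be the ideal generated by the elements of degree at most $t$. Then $\ol J$ agrees with $(g)$ in degrees $\ge t$. So $\ol J$ is $t$-regular, and the relations among the images in $\ol S$ of the generators of $J$ are generated in degrees $\le t+1$. This module of relations surjects onto $(J\cap yS)/yJ$. But for $j\le t+1$,
\[ (J\cap yS)_j\ \subseteq\ (I\cap yS)_j\ =\ yI_{j-1}\ =\ yJ_{j-1}. \]
Therefore $J\cap yS=yJ$, i.e.\ $y$ is a non-zerodivisor on $S/J$. It follows that the Hilbert function of $S/J$ has first difference $\Delta h_W(j)$ for $j\le t$, and $e$ for $j\ge t$.

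Write $J=G\cdot J'$, where $G$ is the greatest common divisor of the elements of $J$. Then $J'$ defines a finite (possibly empty) scheme, say of length $\delta$, and the Hilbert polynomials of $S/J$ and $S/(G)$ differ by $\delta$. Comparing them, we find that $\deg G=e$ and
\[ \delta\ =\ \sum_{j=0}^{t}\big(\Delta h_W(j)-\min\{j+1,e\}\big)\ =\ \sum_j\max\{\Delta h_W(j)-e,\,0\}. \]
Every point of $W$ off the curve $\{G=0\}$ is a zero of $J'$, so there are at most $\delta$ such points. \qed

\end{document}
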